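\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\bb}{\mathbf b}\newcommand{\sg}{\mathsf g}\newcommand{\fm}{\mathfrak m}
\newcommand{\dn}{\frac{d\nu}{\nu}}

\title{Elastic soliton collisions for non-integrable gKdV equations}
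\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that a perfectly elastic collision of solitons does not force a generalized Korteweg--de Vries equation to be integrable. Take any smooth nonlinearity and any stable soliton in the class studied by Martel, Merle and Mu\~noz, any integer $k$, and any sufficiently small second soliton. We construct a $C^k$ perturbation of the nonlinearity, small in $C^1$ and supported near the height of the large soliton, for which the two solitons collide without emitting any radiation. More generally, for every $N$, each such nonlinearity is a $C^1$ limit of $C^k$ nonlinearities having a pure $N$-soliton. This applies in particular to the quartic equation.
\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper is about collisions of solitons for the generalized Korteweg--de Vries (gKdV) equation
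\begin{equation}\label{gkdv}
u_t+(u_{xx}+f(u))_x=0,\qquad (t,x)\in\R\times\R .
\end{equation}
For the KdV, mKdV and Gardner nonlinearities, that is, for linear combinations of $s^2$ and $s^3$, the equation is completely integrable. Its solitons come out of a collision with their original speeds, and nothing else is left behind \cite{Hirota}. It is commonly believed that this can happen only in the integrable cases. We show that it also happens for a dense set of other nonlinearities.

\subsection{Setting and hypotheses}
We consider nonlinearities such that
\begin{equation}\label{hyp}
f(s)=s^m+O(s^{m+1})\quad\hbox{as } s\to0,\qquad m\in\{2,3,4\}.
\end{equation}
A \emph{soliton} is a solution $Q_c(x-ct)$, where $Q_c\in H^1(\R)$ is even, positive, and solves $Q_c''+f(Q_c)=cQ_c$. We call the speed $c>0$ \emph{admissible} for $f$ if $Q_c$ exists and
\begin{equation}\label{adm}
sf(s)>2\int_0^sf\quad\hbox{for }0<s\le Q_c(0),\qquad\qquad \frac d{dc}\int_\R Q_c^2>0 .
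\end{equation}
The first condition is equivalent to the condition $c<c_*(f)$ of Martel and Merle \cite[Claim 2.2]{MMas}, and the second is Weinstein's stability criterion \cite{We}. Admissible solitons are thus orbitally and asymptotically stable. These are the standing assumptions of \cite{MMcol2,Mu}. Small speeds are admissible, and for $f(s)=s^m$ all speeds are.

A \emph{pure $N$-soliton} with speeds $c_1>\dots>c_N>0$ is a solution of \eqref{gkdv} such that, for some $x_j^\pm\in\R$,
\[
\lim_{t\to\pm\infty}\Big\|u(t)-\sum_{j=1}^NQ_{c_j}(\cdot-c_jt-x_j^\pm)\Big\|_{H^1(\R)}=0 .
\]
The collision is then called \emph{elastic}. The limit at $-\infty$ already determines the solution \cite{Ma}, so purity is an infinite set of conditions on $f$ and the speeds.

\subsection{Previous results on collisions in non-integrable cases}
For $f(s)=s^4$, Martel and Merle excluded pure 2-solitons when $c_2\ll c_1$ \cite{MMcol1} and when the speeds are nearly equal \cite{MMinv}. They also excluded pure $N$-solitons in an explicit range of speeds \cite{MMpure}. Liu and Yang \cite{LY} recently excluded pure 2-solitons of this equation for all speeds. For general $f$, the collision with a small soliton is almost elastic \cite{MMcol2}, and Mu\~noz proved the following classification.

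\begin{thm}[Mu\~noz \cite{Mu}]\label{Munoz}
Let $f\in C^{p+1}(\R)$ satisfy \eqref{hyp} with $m=2$ or $3$, and suppose that $f^{(p)}(0)\ne0$, where $p\ge4$. Then \eqref{gkdv} has no pure 2-soliton with $0<c_2\ll c_1\ll1$.
\end{thm}

These results support the belief, recorded in the introductions of \cite{MMcol1,MMpure}, that pure multi-solitons are specific to integrable models. In \cite{Mu}, however, Mu\~noz suggested that the leading term of the defect might vanish for exceptional parameters, and that a pure 2-soliton might even exist. To our knowledge no example was known for \eqref{gkdv}. Non-integrable equations with exact 2-solitons do exist in classes with a special algebraic form, such as Hirota's bilinear equations (see \cite{HZ}). No such structure is available here.

\subsection{Main results}

\begin{thm}[Existence of pure 2-solitons]\label{T1}
Let $f_0\in C^\infty(\R)$ satisfy \eqref{hyp}, let $c_1$ be admissible for $f_0$, with soliton $Q_{c_1}$, and let $k\ge1$. There exist $c_0,C>0$ such that the following holds. For every $0<c_2<c_0$ there exists $g\in C^k(\R)$ such that, with $\ve=c_2^{1/(m-1)}$,
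\begin{enumerate}
\item $g(s)=0$ for $|s-Q_{c_1}(0)|\ge C\ve$, and $\|g\|_{C^1(\R)}\le C\ve^{1/4}$;
\item $c_1$ and $c_2$ are admissible for $f=f_0+g$;
\item equation \eqref{gkdv} with $f=f_0+g$ has a pure 2-soliton with speeds $c_1,c_2$.
\end{enumerate}
\end{thm}

\begin{thm}[Existence of pure $N$-solitons]\label{T2}
Let $f_0,c_1,k$ be as above and let $N\ge2$. There exist $f\in C^k(\R)$ satisfying \eqref{hyp}, with $\|f-f_0\|_{C^1(\R)}$ arbitrarily small, for which \eqref{gkdv} has a pure $N$-soliton with admissible speeds, the largest being $c_1$. The same equation has a pure $j$-soliton for every $2\le j\le N$.
\end{thm}

\begin{rem}
Suppose that $f_0$ satisfies the hypotheses of Theorem \ref{Munoz} and that $k\geq p+1$. The nonlinearity $f$ of Theorem \ref{T1} equals $f_0$ near $0$, so it satisfies them too. The same equation then has inelastic collisions and an elastic one. Since $c_1$ and $c_2/c_1$ can be arbitrarily small in Theorem \ref{T1}, the smallness required in Theorem \ref{Munoz} cannot be removed, and cannot be expressed in terms of the germ of $f$ at $0$. For $f_0(s)=s^4$, the conclusion of \cite{MMcol1,LY} is destroyed by changing the nonlinearity on an arbitrarily short interval.
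\end{rem}

\begin{rem}[Comments on the statements]
The nonlinearity depends on the speeds. There is therefore no conflict with the classification in \cite{Mu} of the equations for which \emph{all} collisions are elastic. The regularity $k$ is arbitrary but finite, and $c_0$ depends on it. Two questions remain open.
\begin{enumerate}
\item Let $f$ be $C^\infty$, or analytic, and suppose that \eqref{gkdv} has one pure 2-soliton. Is $f$ a cubic polynomial on the range of this solution?
\item Does Theorem \ref{T1} hold for comparable speeds?
\end{enumerate}
\end{rem}

\subsection{Sketch of the proof}
We send a large soliton through a small background solution. We look for $u$ and $g$ at the same time, globally in $t$, with $u(-t,-x)=u(t,x)$.
\begin{enumerate}
\item In the frame of the large soliton, each time frequency carries exactly one propagating wave. The radiation is thus a single function of time. We show that a point source $\mu(t)\delta_0$ placed at the crest can cancel it. The reason is that the weight $Q'/Q$ in the virial identity of Martel \cite{Ma2} and Martel--Merle \cite{MMas} vanishes at the crest.
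\item During the collision the crest sinks by an amount of order $\ve$, and then rises back monotonically. If $g$ is supported near its height, then $g(u)$ is close to a point source $\mu(t)\delta_0$. Here $\mu$ is the Abel transform of $g$, evaluated at the height of the crest. Inverting this transform, we can produce any even $\mu$.
\item The height of the crest is a degenerate time coordinate at $t=0$ and at $t=\pm\infty$. We design function spaces in which the two previous steps can be combined without loss of derivatives. Schauder's theorem then gives an exact solution.
\end{enumerate}
The approximate solution is a variant of the first order one in \cite{MMcol1,MMcol2,Mu}. Point sources inverted by fractional integration appear, for a different purpose, in the work of Colliander and Kenig \cite{CK}. Our spaces are 2-microlocal in the spirit of Bony \cite{Bo}.

In Section 2 we construct the approximate solution. In Section 3 we solve the linear problem with no radiation. The theorems are proved in Section 4. The two appendices contain the proofs concerning the function spaces and the crest.

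\section{Construction of an approximate solution}

By scaling we assume $c_1=1$. The small parameter is $c>0$, and we set
\[
\ve=c^{\frac1{m-1}},\qquad \ell=\sqrt\ve,\qquad \la=\sqrt c\,(1-c),\qquad a=\begin{cases}1/4,&m=2,\\ 3/4,&m=3,4.\end{cases}
\]
We fix $k\ge6$ and put $\sigma=k+\frac35$ and $n=4k$. Unless otherwise stated, constants do not depend on $c$, and $o(1)$ refers to $c\to0$. We write $\br x=1+|x|$, and $(\cdot,\cdot)$ for the bilinear $L^2$ pairing in space. A function is \emph{symmetric} if $v(-t,-y)=v(t,y)$.

\subsection{The profiles}
Let $Q$ be the soliton of speed $1$ for $f_0$, and set
\[
A=Q(0),\qquad \kappa=-\tfrac12Q''(0)>0,\qquad V=f_0'(Q),\qquad \cL=-\partial_y^2+1-V .
\]
Call a function \emph{localized} if it is $O(e^{-9|y|/10})$ together with all its derivatives. The kernel of $\cL$ is $\R Q'$. On the orthogonal of $Q'$, the inverse $\cL^{-1}$ preserves parity and localization. Define
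\[
\Lambda=-\cL^{-1}Q,\qquad \Gamma=1+\cL^{-1}V,\qquad a_*=\frac{\int\Lambda}{(\Lambda,Q)},\qquad \Phi=\Gamma+a_*\Lambda,\qquad \Xi(y)=\int_0^y\Phi .
\]
By \eqref{adm}, $(\Lambda,Q)>0$. Since $\cL\Gamma=1$ and $(\Gamma,Q)=-\int\Lambda$, we have
\begin{equation}\label{Phi}
\cL\Phi=1-a_*Q,\qquad (\Phi,Q)=0 .
\end{equation}
Moreover $\Xi=y\pm y_*+O(e^{-9|y|/10})$ at $\pm\infty$, for some $y_*\in\R$. The odd localized function $3\Phi\Phi'+a_*Q\Xi$ equals $\Xi-\cL(\Xi\Phi)$, so it is orthogonal to $Q'$ by \eqref{Phi}. Hence there is an even localized $B$ with
\begin{equation}\label{B}
\cL B'=3\Phi\Phi'+a_*Q\Xi .
\end{equation}
The next lemma says that a positive background lowers the crest of a stable soliton.

\begin{lem}\label{sink}
$\Phi(0)<0$.
\end{lem}
\begin{proof}
For $\psi=\Lambda$ or $\Gamma$ we have $\int_0^\infty Q'\cL\psi=2\kappa\psi(0)$. Thus $\Lambda(0)=A^2/(4\kappa)$ and $\Gamma(0)=-A/(2\kappa)$, and
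\[
\Phi(0)(\Lambda,Q)=-\frac A{4\kappa}\int_\R(2Q-A)\Lambda .
\]
The equation of $\Lambda$ gives $(\Lambda/Q')'=Q^2/(2Q'^2)$ on $(0,\infty)$. Integrating by parts,
\[
\int_\R(2Q-A)\Lambda=2\int_0^\infty(Q^2-AQ)'\frac\Lambda{Q'}=\int_0^\infty\frac{Q^3(A-Q)}{Q'^2}>0.\qedhere
\]
\end{proof}

\subsection{Backgrounds}

\begin{defn}
A function $\bb(t,x)$ is a \emph{hump of order $J$}, with constant $C_0$, if:
\begin{enumerate}
\item[(H1)] $\bb$ is symmetric and $\|\bb\|_{C^J(\R^2)}\le C_0$.
\item[(H2)] For $x\ge C_0(1+|t|)$ we have $\bb=H(e^{t-x})+\mathbf r$. Here $\|H\|_{C^J([0,\infty))}\le C_0$, $H(0)=0$, $H'(0)\ge1/C_0$, and the derivatives of $\mathbf r$ of order $0,\dots,J$ are bounded by $C_0e^{-J(x-C_0|t|)}$.
\item[(H3)] $\bb_x(0,x)\le-C_0^{-1}\min(x,1)e^{-x}$ for $x\ge0$.
\end{enumerate}
\end{defn}

Both theorems follow from the next result, which adds one soliton to a pure multi-soliton. A pure $1$-soliton is just a soliton.

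\begin{prop}[Adding a large soliton]\label{main}
Let $J=8k+10$ and $\gamma\in C_c^J((0,\infty))$. For each small $c$ let $\bb_c$ be a hump of order $J$, with $C_0$ independent of $c$. Assume that
\[
b(t,x)=\ve\,\bb_c(c^{3/2}t,c^{1/2}x)
\]
is a pure $(N-1)$-soliton, with speeds $O(c)$, for the nonlinearity $f_c=f_0+\ve^m\gamma(\cdot/\ve)$. Then for every small $c$ there is $g\in C^k(\R)$, supported in $|s-A|\le C\ve$ and with $\|g\|_{C^1}\le C\ve^{1/4}$, such that \eqref{gkdv} with $f=f_c+g$ has a pure $N$-soliton $u$. Its speeds are $1$ and those of $b$. Moreover $\ve^{-1}u(c^{-3/2}t,c^{-1/2}x)$ is a hump of order $k$, with a constant depending on $c$.
\end{prop}

Until Section 4 we work under these hypotheses.

\subsection{Function spaces}
We use the slow time $z=\tanh(\la t/2)\in[-1,1]$, and also $q=e^{-\la t}$. Let $D=-i\partial_t$ and $p(\tau)=\prod_{j=0}^{n-1}(\tau^2+j^2\la^2)$. For $\nu\ge\la$ set
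\[
h=\la/\nu,\qquad \pi_\nu=\nu^{-2n}p(D),\qquad \Delta_\nu=\pi_\nu e^{-\pi_\nu},\qquad S_\nu=(1+2\pi_\nu)e^{-2\pi_\nu}.
\]
Then $\Delta_\nu$ annihilates $q^j$ for $|j|<n$, and
\begin{equation}\label{LP}
v=S_{\nu_0}v+8n\int_{\nu_0}^\infty\Delta_\nu^2v\,\dn .
\end{equation}
By a shift of contour, the kernel of $(\nu^{-1}\partial_t)^je^{-\pi_\nu}$ is $O(\nu e^{-M\nu|t|})$ for all $j$ and $M$. We introduce the weights
\[
E=e^{-\la(|t|-2|y|)_+},\qquad
\varpi_\nu=\min\Big(\br{\nu t},\Big\langle\frac{\nu t}{\br{\nu^{1/3}\min(|y|,1)}}\Big\rangle^2\Big),\qquad
\Omega_\nu(t,y)=\big(h\min(E,h\varpi_\nu)\big)^\sigma,
\]
and the norms
\[
\|v\|_\cM=\sup_{t,y,\nu}\Big(|v|+\br\nu^{1/4}\frac{|\Delta_\nu v|}{\Omega_\nu}\Big),\qquad
\|v\|_\cX=\|e^{a|y|}v\|_\cM,\qquad
\|\mu\|_\cB=\sup_{t,\nu}\Big(|\mu(t)|+\frac{|\Delta_\nu\mu(t)|}{\Omega_\nu(t,0)}\Big).
\]
The factor $E$ encodes $C^\sigma$ regularity in $z$ up to $z=\pm1$. The factor $\varpi_\nu$ encodes regularity $2\sigma$ at $t=0$, and along the Airy rays that reach the origin. The \emph{core} is the set
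\[
\cC_\nu=\{(t,y):\ |y|\le\min(|t|,1)^{1/3}+\nu^{-1/3}\}.
\]
For operators that are smoothing in time we use the weaker norm
\[
[v]=\sup_{t,y,\nu}e^{a|y|}\Big(|v|+\br\nu\frac{|\Delta_\nu v|}{\Omega_{\min(\nu,1)}}\Big).
\]

\begin{lem}[Properties of the spaces]\label{spaces}
\begin{enumerate}
\item[(i)] If $\la\le\nu'\le\nu$, then $(\nu'/\nu)^{2\sigma}\Omega_{\nu'}\le\Omega_\nu\le C(\nu'/\nu)\Omega_{\nu'}$. On $\cC_\nu$ we have $\Omega_\nu(t,y)\approx\Omega_\nu(t,0)$. With $T=\nu(t-t')$ and $Y=\nu^{1/3}(y-y')$,
\begin{equation}\label{temp}
\Omega_\nu(t',y')\le C\big(\Upsilon\br{y-y'}e^{\la|t-t'|+\la|y-y'|}\big)^{2\sigma}\Omega_\nu(t,y).
\end{equation}
Here $\Upsilon=\br T\br Y$ in general, and $\Upsilon=\br{T/\br Y}$ if $|y'|\ge|y|$ or $(t,y)\in\cC_\nu$.
\item[(ii)] If $|\partial_t^jv_\nu|\le\nu^j\br\nu^{-1/4}\Omega_\nu$ for $j\le2n$, then $\|\int_\la^\infty v_\nu\,d\nu/\nu\|_\cM\le C$. The analogous statement holds in $\cB$.
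\item[(iii)] $C^{-1}[v]\le\|v\|_\cX\le C([v]+[p(D)v])$, with analogous statements in $\cM$ and $\cB$.
\item[(iv)] Let $D_j^\pm=\prod_{i=0}^{j-1}(\mp\la^{-1}\partial_t-i)$, so that $D_j^+=q^j\partial_q^j$. Suppose that, for $\mathbf v$ in bounded sets,
\[
|D_j^\pm\partial_{\mathbf v}^i\Psi(t,y,\mathbf v)|\le CE^{\min(j,\sigma)}\qquad(\pm t\ge0,\ |i|+j\le2n).
\]
Then $\mathbf v\mapsto\Psi(t,y,\mathbf v)$ maps bounded sets of $\cM\times\dots\times\cM$ to bounded sets of $\cM$. In particular $\cM$ is an algebra.
\item[(v)] If $\beta\in\cM$ depends only on $t$ and $\beta(\pm\infty)=0$, then $|\beta|\le Ce^{-\la|t|}\|\beta\|_\cM$ and $\|\la\int_0^t\beta\|_\cM\le C\|\beta\|_\cM$.
\item[(vi)] Let $\|v\|_\cM\le1$. Then $v(\cdot,y)$ is bounded in $C^\sigma(\R_t)$. As a function of $z$ it is bounded in $C^\sigma([-1,1])$, locally uniformly in $y$. For $|y|\le1$, $t\ge0$ and $t'\in\R$,
\begin{equation}\label{modulus}
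|\partial_q^kv(q,y)-\partial_q^kv(q',y)|\le C|q-q'|^{3/5}\min(1,|t-t'|)^{1/4}.
\end{equation}
\item[(vii)] With equivalent norms, $\mu\in\cB$ if and only if $\mu=\Pi(z)+\mu^\flat(z)$, where $\Pi$ is a polynomial of degree at most $2k+1$ and $\mu^\flat$ is \emph{flat}:
\[
\sup_{0<r\le1}r^{-2\sigma}\|\mu^\flat(r\,\cdot)\|_{C^\sigma(1/4\le|z|\le1)}<\infty .
\]
\end{enumerate}
\end{lem}

The proof is given in Appendix \ref{AppA}.

\subsection{Decomposition of the solution and size of the error}
Near the crest we use the variables $(z,\eta)$, with $\eta=y/\ell$, on $\cD=[-1,1]\times[-L,L]$. The constant $L$ is fixed below. Set
\[
\|v\|_*=\|v\|_\cX+\|v\|_{C^\sigma(\cD)}+\sup e^{a|y|}|v_y| .
\]
Let $\cK$ be the set of pairs $(v,\beta)$, with $v$ symmetric and $\beta(t)$ even, such that
\[
\beta(\pm\infty)=0,\qquad \|v\|_*+\|\beta\|_\cM\le\ve^{5/3}.
\]
To such a pair we associate
\begin{gather*}
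\rho(t)=\int_0^t\big(a_*b(t',t')+\beta(t')\big)dt',\qquad y=x-t-\rho(t),\qquad Z_j=(\partial_x^jb)\big(t,t+\rho(t)+\Xi(y)\big),\\
w=\Phi Z_0+B'Z_1+B\Phi Z_2,\qquad W=w+v,\qquad u(t,y)=Q(y)+W(t,y).
\end{gather*}
The shape of the crest is described by
\[
U(z,\eta)=\frac{u(t,\ell\eta)-u(0,0)}\ve,\qquad \Theta(z)=|\Phi(0)|\,\frac{b(0,0)-b(t,t)}\ve,\qquad U_0=\Theta(z)-\kappa\eta^2 .
\]

\begin{prop}[Error terms]\label{approx}
For $(v,\beta)\in\cK$ the following hold.
\begin{enumerate}
\item Equation. There is a symmetric $F_0$, with $\|F_0\|_\cX\le C\ve^{7/4}$ and $\|F_0\|_{C^\sigma(\cD)}\le C\ve$, such that
\[
u_t+\big(u_{yy}-(1+\dot\rho)u+f_c(u)\big)_y=v_t+(-\cL v-\beta Q+F_0)_y .
\]
\item Mass. There is an even $\fm(t)$, with $\|\fm\|_\cB\le C\ve^2$, such that $\int u^2=\int Q^2+\int b^2+2(v,Q)-2\fm$.
\item Crest. We have $\|W\|_\cM\le C\ve$, with $C$ independent of $L$. The function $\Theta$ is even and bounded in $C^{2n}([-1,1])$, and $\Theta'(z)\ge z/C$ on $[0,1]$. Finally,
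\begin{equation}\label{shape}
\|U-U_0\|_{C^\sigma(\cD)}+\sup_{|\eta|\le L}\|(U-U_0)(\cdot,\eta)\|_\cB=o(1).
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
Let $\partial^j$ be a derivative of order $j\le4$ and let $0\le\theta\le1$. The function
\[
\Psi(t,y,\mathbf v)=(\partial^j\bb_c)\big(c^{3/2}t,\sqrt c\,(t+\theta\Xi(y))+\mathbf v\big)
\]
satisfies the hypothesis of Lemma \ref{spaces}(iv). Indeed, for $|t|\le2|y|+C/\la$ we have $E\approx1$, and (H1) suffices. For larger $t>0$, (H2) writes $\Psi$ as a $C^{2n}$ function of $e^{-\la t-\sqrt c\theta\Xi-\mathbf v}=O(E)$, plus a remainder $O(e^{-J\la t/4})$. Negative times follow by symmetry. Using also Lemma \ref{spaces}(v), we obtain in $\cM$
\[
\dot\rho=O(\ve),\qquad \sqrt c\,\rho=O(\ve),\qquad Z_j=O(\ve c^{j/2}).
\]
Since $c\le\ve$, Taylor's formula gives, again in $\cM$,
\begin{equation}\label{taylor}
Z_0-\Xi Z_1-b(t,t)=\br y^2O(\ve^2),\qquad Z_1-b_x(t,t)=\br yO(\ve^2).
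\end{equation}

(1) We have $w=\partial_y\big[\int_{+\infty}^{t+\rho+\Xi}b\,dx+BZ_1\big]$. The equation of $b$ gives
\[
w_t=\partial_y\big[(1+\dot\rho)(Z_0+BZ_2)-Z_2-f_c(Z_0)+Bb_{tx}\big].
\]
By \eqref{Phi} and \eqref{B}, there are localized functions $\phi_j$ such that
\[
Z_0+BZ_2-Z_2-\cL w=a_*Q(Z_0-\Xi Z_1)+\sum_{j=2}^4\phi_jZ_j .
\]
So the identity holds with
\begin{align*}
F_0={}&a_*Q\big(Z_0-\Xi Z_1-b(t,t)\big)+\sum_{j=2}^4\phi_jZ_j+Bb_{tx}+\dot\rho\,(Z_0+BZ_2-W)\\
&+\big[f_0(Q+W)-f_0(Q)-VW-f_0(W)\big]+\big[f_0(W)-f_0(Z_0)\big]+\ve^m\big[\gamma(u/\ve)-\gamma(Z_0/\ve)\big].
\end{align*}
We have $\|W-Z_0\|_\cX\le C\ve$, and the first bracket is $QW^2$ times a smooth function of $(Q,W)$. Hence all terms but the last are $O(\ve^2)$ in $\cX$. The last bracket is a function of $y$, $Z_0/\ve$ and $e^{a|y|}(W-Z_0)/\ve$. It is bounded, with its derivatives in the last two arguments, by
\[
C\min\big(1,Q/\ve+e^{-a|y|}\big)\le C\ve^{-a}e^{-a|y|}.
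\]
By Lemma \ref{spaces}(iv), the last term is $O(\ve^{m-a})=O(\ve^{7/4})$ in $\cX$. On $\cD$ we have $\gamma(u/\ve)=0$, and each term is $O(\ve)$ in $C^\sigma(\cD)$.

(2) Since $\int b^2dx=\int\Phi Z_0^2\,dy$, we have $\fm=-(w,Q)-\frac12\int(W^2-\Phi Z_0^2)$. The last integrand is $O(\ve^2)$ in $\cX$. Also $(w,Q)=O(\ve^2)$ in $\cB$, by \eqref{taylor}, \eqref{Phi} and the oddness of $\Phi\Xi Q$ and $B'Q$.

(3) The properties of $\Theta$ follow from (H2) when $\sqrt c\,t$ is large. When $\sqrt c\,t$ is bounded they follow from (H1) and (H3), because $\partial_t\bb_c(0,0)=0$. In both norms of \eqref{shape} we have
\[
\frac{Q(\ell\eta)-A}\ve=-\kappa\eta^2+O(\ve),\qquad \frac w\ve=\Phi(0)\frac{b(t,t)}\ve+O(\ve),\qquad \frac v\ve=O(\ve^{2/3}).
\]
We conclude by Lemma \ref{sink}.
\end{proof}

By symmetry, $U$ and $\nabla U$ vanish at the origin. We fix $L$ so large that, for small $c$,
\begin{equation}\label{cone}
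U<-3\ \hbox{ for all }|\eta|\ge L/2,\qquad\qquad \{U\ge0\}\subset\{|\eta|\le L|z|/2\}.
\end{equation}
On $\cD$, the function $U(z,\cdot)$ has a unique critical point $\eta_1(z)$, which is a nondegenerate maximum. We denote the position and the height of the crest by
\[
X(t)=\ell\eta_1(z),\qquad \omega(z)=U(z,\eta_1(z)).
\]
The function $\eta_1$ is odd and $o(1)$ in $C^{\sigma-1}$, so $|X|+|\dot X|\le\ell$. Since $\omega'=U_z(z,\eta_1)$, the even function $\omega$ satisfies $\omega-\Theta=o(1)$ in $C^\sigma$. In particular $\omega'\approx z$ on $[0,1]$. For $\nu\ge1$, the function $X_\nu=S_\nu X$ is odd, and
\begin{equation}\label{Xnu}
|X_\nu|\le C\ell\min(1,|t|),\qquad |X_\nu-X|\le C\ell/\nu,\qquad |\partial_t^jX_\nu|\le C\ell\nu^{j-1}\quad(j\ge1).
\end{equation}

\section{Cancellation of the radiation}

\subsection{The free equation}
Consider
\begin{equation}\label{free}
v_t+(v_{yy}-v+F)_y=0 .
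\end{equation}
At time frequency $\tau$, the characteristic equation is $r^3-r+i\tau=0$. For real $\tau=\xi^3+\xi$ its roots are
\[
r_0=i\xi,\qquad r_\pm=-\tfrac i2\xi\pm\big(1+\tfrac34\xi^2\big)^{1/2}.
\]
They extend holomorphically, as symbols of order $1/3$, to a strip $|\operatorname{Im}\tau|\le2\vartheta$. For small $\vartheta$ we have there $|\operatorname{Re}r_0|\le\frac1{40}$ and $\pm\operatorname{Re}r_\pm\ge\max(\frac{19}{20},\br\tau^{1/3}/C)$. Let
\[
e_j=\frac{r_je^{r_jy}}{3r_j^2-1},\qquad K^+=-e_-1_{y>0}+(e_++e_0)1_{y<0},\qquad K^-=K^+-e_0 .
\]
We use the same letters for the corresponding operators, which are multipliers in $t$ and convolutions in $y$. The kernels $K^\pm$ are continuous in $y$, and both $K^\pm F$ solve \eqref{free}. The first solution decays on the right and the second on the left. They coincide if the \emph{radiation}
\[
RF(t,y)=\int_\R e^{r_0(D)(y-y')}F(\cdot,y')\,dy'
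\]
vanishes.

\begin{lem}[Kernel estimates]\label{kernel}
Let $\nu\ge1$, $T=\nu(t-t')$ and $Y=\nu^{1/3}(y-y')$. Let $\mathsf K$ be the kernel of $\Delta_\nu e^{r_0y}$ or of $\nu^{1/3}\Delta_\nu e_0$, or any fixed derivative of these kernels with respect to $T$ and $Y$. If $(t,y)\in\cC_\nu$, or if $y$ lies between $0$ and $y'$, then
\begin{equation}\label{osc}
|\mathsf K(t-t',y-y')|\,\frac{e^{-a|y'|}\Omega_\nu(t',y')}{e^{-a|y|}\Omega_\nu(t,y)}\le C\nu\br Y^{-1/2}\br{T/\br Y}^{-4}e^{-|y-y'|/20}.
\end{equation}
For $\nu^{1/3}\Delta_\nu e_\pm$ on $\mp(y-y')>0$, the left side is always at most $C\nu\br T^{-4}\br Y^{-4}e^{-|y-y'|/20}$. For $\nu=1$, the same bounds hold with $S_1$ in place of $\Delta_1$ and with any of the weights $\Omega_{\nu'}$, $\la\le\nu'\le1$.
\end{lem}

\begin{proof}
We first show that
\begin{equation}\label{raw}
|\mathsf K(t-t',y-y')|\le C\nu\br Y^{-1/2}\br{T/\br Y}^{-n}e^{-\vartheta|t-t'|+|y-y'|/20}.
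\end{equation}
Take $t'=y'=0$. Shift the contour to $\operatorname{Im}\tau=\vartheta\operatorname{sgn}t$, and cut it into dyadic pieces $\br\tau\sim M$. We keep $\tau t+\xi(\tau)y$ as the phase. The remaining part of $e^{r_0y}$ is a symbol of order $0$, with seminorms $O(e^{|y|/20})$. The multiplier $\Delta_\nu$ supplies a factor $(M/\nu)^{2n}$ for $M\le\nu$, and rapid decay for $M\ge\nu$.

For large $M$ we have $|\xi''|\approx M^{-5/3}$, so van der Corput's lemma bounds the normalized piece by $CM\br{M^{1/3}y}^{-1/2}$. If $M|t|\ge C\br{M^{1/3}y}$, integration by parts bounds it by $CM\br{Mt}^{-n-1}$. For bounded $M$, powers of $\br y$ are absorbed by the exponential. Summing over $M$ gives \eqref{raw}. For $e_\pm$, integration by parts alone gives the bound $C\nu\br T^{-n}\br Y^{-n}e^{-\vartheta|t|-9|y|/10}$.

Now apply \eqref{temp}, noting that $n\ge2\sigma+4$. In the cases covered by \eqref{osc} we have $e^{a|y|-a|y'|}\le Ce^{-a|y-y'|}$. In general this ratio is at most $e^{3|y-y'|/4}$.
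\end{proof}

We glue $K^+F$ and $K^-F$ along the crest, and we measure the radiation there. Fix a smooth $\chi$ with $\chi=0$ on $(-\infty,-1]$ and $\chi(y)+\chi(-y)=1$. Put $\chi_\nu=\chi(\nu^{1/3}(y-X_\nu(t)))$ and
\begin{align*}
\cT_XF&=\chi S_1K^+F+(1-\chi)S_1K^-F+8n\int_1^\infty\big[\chi_\nu\Delta_\nu^2K^+F+(1-\chi_\nu)\Delta_\nu^2K^-F\big]\dn,\\
\cR_XF(t)&=(S_1RF)(t,0)+8n\int_1^\infty(\Delta_\nu^2RF)(t,X_\nu(t))\,\dn .
\end{align*}
We write $\cT_0,\cR_0$ when $X$ is replaced by $0$. These operators preserve reality and symmetry. If $\delta_0$ is the Dirac mass at $y=0$, then $\cR_0(\mu\delta_0)=\mu$.

We say that an integrand above has \emph{size} $M_\nu$ if, for $j\le2n$, its $j$-th time derivative is bounded by $CM_\nu\nu^je^{-a|y|}\Omega_\nu$. For $\cR_X$ we take $y=0$ in this bound. By Lemma \ref{spaces}(ii), size $\nu^{-1/4}$ gives a bound in $\cX$, and size $1$ gives a bound in $\cB$. By \eqref{Xnu}, a time derivative falling on $X_\nu$ produces an extra factor $\ell$.

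\begin{lem}\label{TR}
For $F\in\cX$ and $\mu\in\cB$,
\begin{gather*}
\|\cT_0F\|_\cX+\|\cR_0F\|_\cB\le C\|F\|_\cX,\qquad \|\cT_0(\mu\delta_0)\|_\cX\le C\|\mu\|_\cB,\\
\|(\cT_X-\cT_0)F\|_\cX+\|(\cR_X-\cR_0)F\|_\cB\le C\ell^{1/4}\|F\|_\cX .
\end{gather*}
\end{lem}

\begin{proof}
On the support of $\chi_\nu$, either $y\ge0$ or $(t,y)\in\cC_\nu$. The part $e_0$ of $K^+$ involves only $y'>y$. So Lemma \ref{kernel} applies, and likewise for $K^-$ and $R$. We let one factor $\Delta_\nu$ act on $F$ and put the other in the kernel.

The right side of \eqref{osc} has integral $O(\nu^{1/6})$ in $(t',y')$. For $\|F\|_\cX=1$, the integrands of $\cT$ and $\cR$ therefore have sizes $\nu^{-5/12}$ and $\nu^{-1/12}$. Replacing $X_\nu$ by $0$ changes them only inside $\cC_\nu$. The difference carries an extra factor $\min(1,\ell\nu^{1/3})\le\ell^{1/4}\nu^{1/12}$. For the source $\mu\delta_0$, the part $e_0$ occurs only with $|Y|\le1$, so the integrand of $\cT_0$ has size $\nu^{-1/3}\|\mu\|_\cB$.

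The terms containing $S_1$ commute with every $\Delta_\nu$. By the last assertion of Lemma \ref{kernel}, they are bounded in the norm $[\,\cdot\,]$ together with their time derivatives. We conclude by Lemma \ref{spaces}(iii).
\end{proof}

\subsection{Existence theory for a model problem}
We now add the potential and let the point source absorb the radiation. Two modulation parameters $\alpha,\beta$ are needed. We will see in Section 4 that $\alpha$ vanishes for the actual solution. With $\Sigma=e^{-D^2}$, they are fixed by
\begin{equation}\label{mod}
\Sigma\big((v,Q)-\fm\big)+\|Q'\|_{L^2}^2\frac{1-\Sigma}{iD}\,\alpha=0,\qquad
\Sigma(v,Q')+\|Q'\|_{L^2}^2\frac{1-\Sigma}{iD}\,\beta=0 .
\end{equation}

\begin{prop}[Point source at the crest]\label{model}
There is a bounded linear map $\mathcal S:(F_1,\fm)\mapsto(v,\alpha,\beta,\mu)$ from $\cX\times\cB$ to $\cX\times\cM\times\cM\times\cB$ such that $\alpha,\beta$ depend only on $t$, \eqref{mod} holds, and
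\[
v=\cT_0F,\qquad \cR_0F=0,\qquad\hbox{where }\ F=Vv+\alpha Q'-\beta Q+F_1+\mu\delta_0 .
\]
If $F_1$ is symmetric and $\fm$ is even, then $v$ is symmetric, $\alpha$ is odd, and $\beta,\mu$ are even.
\end{prop}

\begin{proof}
Let $\cT^\circ F=\cT_0(F-(\cR_0F)\delta_0)$, which is bounded on $\cX$. After eliminating $\mu$, we must solve \eqref{mod} and
\begin{equation}\label{red}
v=\cT^\circ(Vv+\alpha Q'-\beta Q+F_1).
\end{equation}
This system commutes with time translations, so we study it at each frequency $\tau$. Let $L^\infty_\theta=e^{-\theta|y|}L^\infty(\R)$. For $\frac18\le\theta\le\frac78$, the symbol $\cT^\circ(\tau)$ is holomorphic in the strip, and has norm $O(\br\tau^{-1/3})$ on $L^\infty_\theta$. Multiplication by $V$ maps $L^\infty_{1/8}$ into $L^\infty_{7/8}$, and $\cT^\circ(\tau)V$ is compact on $L^\infty_{1/8}$. So the system is Fredholm of index $0$ on $L^\infty_{1/8}\times\mathbb C^2$.

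Let $(v,\alpha,\beta)$ be in its kernel for a real $\tau$. Then $v\in H^1$ decays exponentially, and
\[
i\tau v=(\cL v-\alpha Q'+\beta Q-\mu\delta_0)' .
\]

\emph{Case $\tau\ne0$.} Pairing with $Q$ gives $i\tau(v,Q)=\alpha\|Q'\|_{L^2}^2$, so $\alpha=0$ by \eqref{mod}. Set $\tilde v=v-\beta Q'/(i\tau)$ and $\psi=\cL\tilde v-\mu\delta_0$. Then $\psi'=i\tau\tilde v$, the function $\psi\in H^2$ decays exponentially, and
\[
\cL\psi'=i\tau(\psi+\mu\delta_0).
\]
Let $\varphi=-Q'/Q$. Then $\varphi(0)=0$, and $Q^2\varphi'=Qf_0(Q)-2\int_0^Qf_0>0$ by \eqref{adm}. We pair the last equation with $\varphi\bar\psi$ and take real parts. The point source does not contribute. The virial identity \cite[Lemma 3.2]{MMas} gives
\[
0=-\operatorname{Re}\int\psi'\,\cL(\varphi\bar\psi)=\frac32\int\big|(\psi/Q)'\big|^2Q^2\varphi' .
\]
So $\psi$ is a multiple of $Q$, and $\cL\psi'=0$. Hence $\psi=0$, $\mu=0$ and $\tilde v=0$. The second equation in \eqref{mod} then gives $\beta=0$.

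\emph{Case $\tau=0$.} Here $K^\pm=\frac12e^{-|y|}$ and $\cR_0F=\int F$. So
\[
\cL v=\alpha Q'-\beta Q+\mu\delta_0,\qquad \int v=(v,Q)=(v,Q')=0 .
\]
Pairing with $Q'$ gives $\alpha=0$. Pairing with $\Phi$ gives $\mu\Phi(0)=0$ by \eqref{Phi}, so $\mu=0$ by Lemma \ref{sink}. Pairing with $\Lambda$ gives $\beta=0$, and then $v=0$.

For large $|\operatorname{Re}\tau|$, \eqref{mod} expresses $\alpha,\beta$ in terms of $v,\fm$ with rapidly decaying coefficients, and \eqref{red} is solved by a Neumann series. Hence the system has a bounded holomorphic inverse in a strip $|\operatorname{Im}\tau|\le\vartheta'$, with $\vartheta'>0$ independent of $c$. Iterating \eqref{red},
\[
v=\sum_{j=0}^{6n+6}(\cT^\circ V)^j\cT^\circ F_1+v^\sharp .
\]
The sum is bounded in $\cX$. The symbol of $(F_1,\fm)\mapsto(v^\sharp,\alpha,\beta)$ is $O(\br\tau^{-2n-2})$ from $L^\infty_{1/8}\times\mathbb C$ to $L^\infty_{7/8}\times\mathbb C^2$. So its kernel in time is $O(e^{-\vartheta'|t|})$, together with $2n$ derivatives. For $\nu\le1$ we have
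\[
C^{-1}\Omega_\nu(t,0)\le\Omega_\nu(t,y)\le Ce^{2\sigma\la|y|}\Omega_\nu(t,0).
\]
Thus \eqref{temp} and Lemma \ref{spaces}(iii) bound $v^\sharp$ in $\cX$ and $\alpha,\beta$ in $\cM$. Finally $\mu=-\cR_0(Vv+\alpha Q'-\beta Q+F_1)\in\cB$. The symmetries follow from uniqueness at each frequency.
\end{proof}

\subsection{The nonlinearity as a point source}
Fix a $(k+1)$-dimensional space $\mathcal P\subset C_c^\infty((-2,-1))$ on which the functionals $\int\sg(s)|s|^{-j-1/2}ds$, $0\le j\le k$, are independent. A \emph{profile} is a function $\sg=\sg_-+\sg_+$, where $\sg_-\in\mathcal P$ and $\sg_+\in C^{\sigma-1/2}(\R)$ is supported in $[0,\Theta(1)+1]$. We write $\|\sg\|$ for its $C^{\sigma-1/2}$ norm. To a profile we associate
\begin{equation}\label{defg}
g(s)=\frac1\ell\,\sg\Big(\frac{s-u(0,0)}\ve\Big),\qquad G=g(u)=\frac{\sg(U)}\ell,\qquad \cA\sg=\int_\R G\,dy=\int_\R\sg(U)\,d\eta .
\end{equation}
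The next two lemmas are proved in Appendix \ref{AppB}.

\begin{lem}[Abel inversion]\label{abel}
For every profile, $\cA\sg$ is even and $\|\cA\sg\|_\cB\le C\|\sg\|$. Conversely, every even $\mu\in\cB$ equals $\cA\sg$ for a profile $\sg$ that depends linearly on $\mu$ and satisfies $\|\sg\|\le C\|\mu\|_\cB$. The function $G=G[\mu]$ is uniquely determined by $\mu$.
\end{lem}

\begin{lem}[Concentration at the crest]\label{atoms}
Let $\|\sg\|\le1$ and $\nu\ge\la$. There is a function $\ell_\nu(t)$, with $0<\ell_\nu\le C\ell\br\nu^{-1/3}$, such that
\[
\Delta_\nu G=G_*+\sum_{j=0}^2(\ell_\nu\partial_y)^jG_j ,
\]
where all terms are supported in $|y|\le L\ell$ and
\[
|G_*|\le\frac C\ell\br\nu^{-1/4}\Omega_\nu,\qquad |G_j|\le\frac C{\ell_\nu}\Big\langle\frac{y-X(t)}{\ell_\nu}\Big\rangle^{-9/5}\Omega_\nu .
\]
\end{lem}

Thus, at time frequency $\nu$, the main part of $G$ lives on a scale much smaller than the wavelength $\nu^{-1/3}$ of the radiation. This has the following consequence.

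\begin{prop}\label{compare}
If $\mu=\cA\sg$, then $\|\cT_XG-\cT_0(\mu\delta_0)\|_\cX+\|\cR_XG-\mu\|_\cB\le C\ell^{1/4}\|\sg\|$.
\end{prop}

\begin{proof}
Assume $\|\sg\|=1$. We insert Lemma \ref{atoms} and move the derivatives $\ell_\nu\partial_y$ onto the kernels. Each of them gains a factor $\ell_\nu\nu^{1/3}\le C\ell$. The Dirac mass in $\partial_y^2K^\pm$ contributes $\Delta_\nu(\ell_\nu^2G_2)$, which has size $\ell\nu^{-1/3}$. Note also that $\Delta_\nu\mu=\int(G_*+G_0)\,dy$.

Let $Y'=(y'-X(t'))/\ell_\nu(t')$. By \eqref{Xnu} and $|X(t)-X(t')|\le2\ell|t-t'|^{1/3}$,
\begin{equation}\label{dist}
\nu^{1/3}|y'-X_\nu(t)|\le C\ell\big(\br{Y'}+\br T^{1/3}\big).
\end{equation}
The right side of \eqref{osc} is at most $C\nu\br Y^{11/14}\br T^{-9/7}$, and
\begin{equation}\label{conv}
\iint\big(\br{Y'}+\br T^{1/3}\big)^{11/14}\br T^{-9/7}\br{Y'}^{-9/5}\,dY'\,dT<\infty .
\end{equation}

\emph{The operator $\cT$.} In the part $e_0$ of $\chi_\nu K^+$ we have $y'>y\ge X_\nu(t)-\nu^{-1/3}$. Hence $|Y|\le1+\nu^{1/3}|y'-X_\nu(t)|$, and the same holds for $(1-\chi_\nu)K^-$. By \eqref{dist} and \eqref{conv}, the terms $G_j$ give integrands of size $\nu^{-1/3}$. For the parts $e_\pm$ this is immediate. The term $G_*$ gives size $\nu^{-5/12}$, as in Lemma \ref{TR}. So the integrands of $\cT_XG$ and $\cT_0(\mu\delta_0)$ both have size $\nu^{-1/3}$.

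If $\ell\nu^{1/3}\le1$, we replace $y'$ and $X_\nu$ by $0$ in the kernel and in the cutoff. The mean value theorem shows that the difference of the two integrands has size $\ell$. In all cases it has size $\min(\nu^{-1/3},\ell)\le\ell^{1/4}\nu^{-1/4}$.

\emph{The operator $\cR$.} By \eqref{dist} and \eqref{conv}, the terms $G_1,G_2$ have size $\ell$. The terms $G_0,G_*$ are integrated against
\[
\mathsf K(t-t',X_\nu(t)-y')-\mathsf K(t-t',0).
\]
Including the weights, this kernel is at most $C\nu|Y|^{11/14}\br T^{-9/7}$, where $Y=\nu^{1/3}(X_\nu(t)-y')$. For $|Y|\le1$ this follows from the mean value theorem. So $G_0$ gives size $\ell^{11/14}$. The term $G_*$ gives size $\nu^{-1/12}\min(1,\ell\nu^{1/3})\le\ell^{1/4}$, as in Lemma \ref{TR}.

\emph{The terms with $S_1$.} Apply $\Delta_\nu$, for any $\nu\ge\la$, and insert Lemma \ref{atoms} again. The kernels are Lipschitz in $y'$, and both $|y'|$ and $\ell_\nu$ are $O(\ell)$. So these terms, applied to $G-\mu\delta_0$, are $O(\ell)$ in the norm $[\,\cdot\,]$ together with their time derivatives. We conclude by Lemma \ref{spaces}(iii).
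\end{proof}

\begin{lem}[No radiation]\label{norad}
Let $F=F_1+G$ with $F_1\in\cX$. If $\cR_XF=0$, then $RF=0$ and $v=\cT_XF$ solves \eqref{free}.
\end{lem}

\begin{proof}
Write $R=RF$ and $M=\sup_{t,\,|y|\le1}|R_y|$. By \eqref{raw}, $M$ is finite, because $\Delta_\nu F=O(\nu^{-k}e^{-a|y|})$ for fixed $c$. The hypothesis reads
\[
R(t,X(t))=\int_0^{X(t)}S_1R_y\,dy+8n\int_1^\infty\int_{X_\nu(t)}^{X(t)}\Delta_\nu^2R_y\,dy\,\dn .
\]
By \eqref{Xnu}, the inner integral is $O(\ell M/\nu)$ and its time derivative is $O(\ell M)$. So $R(t,X(t))$ is $O(\ell M)$ in $C^{9/10}(\R)$. Fix $t_0$ and let $\psi(t)=R(t,X(t_0))$. Then
\[
|\psi|\le C\ell M,\qquad |\psi(t)-\psi(t_0)|\le C\ell M|t-t_0|^{9/10}.
\]
Now $R_y(\cdot,y)=r_0e^{r_0(y-X(t_0))}\psi$. We expand this by \eqref{LP} with $\nu_0=1$, and use that $\Delta_\nu$ annihilates constants. For $|y|\le1$, \eqref{raw} gives
\[
|R_y(t_0,y)|\le C\ell M\Big(1+\int_1^\infty\nu^{\frac13-\frac9{10}}\big(\nu^{\frac13}\big)^{\frac12+\frac9{10}}\dn\Big)\le C\ell M .
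\]
Hence $M=0$ for small $c$. Then $\psi=0$ and $R=0$, so $\cT_XF=K^+F=K^-F$.
\end{proof}

\subsection{Resolution of the linear problem}

\begin{prop}\label{linear}
Take an element of $\cK$, and let $u,X,F_0,\fm$ be the associated functions. There is a unique $(v,\alpha,\beta,\mu)\in\cX\times\cM\times\cM\times\cB$, with the symmetries of Proposition \ref{model}, that satisfies \eqref{mod} and
\begin{equation}\label{sys}
v=\cT_XF,\qquad \cR_XF=0,\qquad F=Vv+\alpha Q'-\beta Q+F_0+G[\mu].
\end{equation}
It solves \eqref{free}, and
\begin{equation}\label{est}
\|v\|_*+\ell\|v_{yy}\|_{L^\infty}+\|\alpha\|_\cM+\|\beta\|_\cM+\|\mu\|_\cB\le C\ve^{7/4}.
\end{equation}
\end{prop}

\begin{proof}
Set
\[
F^0=F-G[\mu]+\mu\delta_0,\qquad \mu_1=\cR_0F^0-\cR_XF,\qquad v_1=\cT_XF-\cT_0F^0+\cT_0(\mu_1\delta_0).
\]
Then \eqref{sys} says that $v-v_1=\cT_0(F^0-\mu_1\delta_0)$ and $\cR_0(F^0-\mu_1\delta_0)=0$. So the problem is equivalent to
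\[
(v-v_1,\alpha,\beta,\mu-\mu_1)=\mathcal S\big(F_0+Vv_1,\ \fm-(v_1,Q)\big).
\]
By Lemmas \ref{TR} and \ref{abel} and Proposition \ref{compare},
\[
\|v_1\|_\cX+\|\mu_1\|_\cB\le C\ell^{1/4}\big(\|v\|_\cX+\|\alpha\|_\cM+\|\beta\|_\cM+\|\mu\|_\cB+\|F_0\|_\cX\big).
\]
The contraction principle gives existence, uniqueness, and the bounds in $\cX$, $\cM$ and $\cB$. Lemma \ref{norad} gives \eqref{free}.

Integrating \eqref{free} from either end gives $v_{yy}=v-F+\int_y^{\pm\infty}v_t$. We have
\[
|v_t|+|F|\le C\ve^{7/4}\big(e^{-a|y|}+\ell^{-1}1_{|y|\le L\ell}\big),
\]
and the bounds on $v_y$ and $v_{yy}$ follow. On $\cD$ the equation reads
\[
v_{\eta\eta\eta}=\ve\,\partial_\eta(v-F)-\tfrac12\ell^3\la(1-z^2)v_z .
\]
Here $\ve(F-Vv)$ is $O(\ve^{7/4})$ in $C^{\sigma-1}(\cD)$. We use Bernstein's theorem \cite{Kr}: for non-integer $r$, a function on a rectangle that is uniformly $C^r$ in each variable separately is $C^r$, with control of the norm. By Lemma \ref{spaces}(vi), $v$ is $C^\sigma$ in $z$. With the bound on $v_{yy}$, this gives $v\in C^{8/5}(\cD)$. If $v\in C^r(\cD)$ with $r\le\sigma-1$, the equation shows that $v$ is $C^{r+2}$ in $\eta$, and hence $v\in C^{r+1}(\cD)$. After finitely many steps, $\|v\|_{C^\sigma(\cD)}\le C\ve^{7/4}$.
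\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Proposition \ref{main}]
{\bf 1. The fixed point.} To an element of $\cK$ we associate the solution $(v,\alpha,\beta,\mu)$ of Proposition \ref{linear}, and then the pair
\[
\big(v-\beta(\infty)\Lambda,\ \beta-\beta(\infty)\big).
\]
This subtraction does not change $\cL v+\beta Q$. By \eqref{est}, we have defined a map of $\cK$ into itself.

The set $\cK$ is convex. By Lemma \ref{spaces}(vi) and Ascoli's theorem, it is compact for uniform convergence. Along a convergent sequence in $\cK$, the functions $\rho,u,X,F_0,\fm$ converge uniformly. The solutions of Proposition \ref{linear} and their profiles have uniformly convergent subsequences. By dominated convergence, any limit satisfies \eqref{mod}, \eqref{sys} and $\cA\sg=\mu$. By uniqueness, the map is continuous.

Schauder's theorem gives a fixed point $(v,\beta)\in\cK$, which satisfies \eqref{est}. Let $g$ be given by \eqref{defg}, and let $f=f_c+g$. Then $g\in C^k$ is supported in $|s-A|\le C\ve$, and $\|g\|_{C^1}\le C\ve^{7/4-3/2}$. By Proposition \ref{approx}(1),
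\begin{equation}\label{almost}
u_t+\big(u_{yy}-(1+\dot\rho)u+f(u)+\alpha Q'\big)_y=0 .
\end{equation}

{\bf 2. The parameter $\alpha$ vanishes.} By \eqref{almost} and Proposition \ref{approx}(2),
\[
\frac d{dt}\big((v,Q)-\fm\big)=\frac12\frac d{dt}\int u^2=\alpha\big(\|Q'\|_{L^2}^2-(Q'',W)\big).
\]
We differentiate the first equation of \eqref{mod}. The constant multiple of $\Lambda$ drops out, and we get
\[
\|Q'\|_{L^2}^2\,\alpha=\Sigma\big(\alpha\,(Q'',W)\big).
\]
So $\|\alpha\|_{L^\infty}\le C\ve\|\alpha\|_{L^\infty}$, and $\alpha=0$. Thus $u(t,x-t-\rho(t))$ solves \eqref{gkdv}.

{\bf 3. Behavior as $t\to\pm\infty$.} In this step constants may depend on $c$. The bootstrap at the end of the proof of Proposition \ref{linear}, applied on unit squares in $(t,y)$, shows that the derivatives of $v$ of order at most $k$ are $O(e^{-a|y|})$. By Lemma \ref{spaces}(v) and (vi), as $t\to+\infty$ we have $\rho(t)\to\rho_\infty$, $\dot\rho(t)\to0$, and $v(t)\to v_\infty$ in $H^1$.

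By (H2), $w(t)\to0$ locally uniformly. Passing to the limit in \eqref{almost}, we see that $Q^*=Q+v_\infty$ is a decaying solution of $(Q^*)''+f(Q^*)=Q^*$ with $Q^*(0)>0$. So $Q^*$ is a translate of the soliton of speed $1$ for $f$.

Next, the function $w(t,y)-b(t,t+\rho+y-y_*)$ and its $y$-derivative tend to $0$ pointwise. They are $O(e^{-|y|/2})$ for $y\le0$. By (H2), they are $O(e^{-\sqrt cy})$ for $y\ge0$ and $t\geq 0$. So this function tends to $0$ in $H^1$. In the original variables,
\[
\big\|u(t)-Q^*(\cdot-t-\rho_\infty)-b(t,\cdot-y_*)\big\|_{H^1}\to0\qquad\hbox{as }t\to+\infty .
\]
Since $|b|\le C\ve$, the function $b$ is also a pure $(N-1)$-soliton for $f$. The limit $t\to-\infty$ follows by symmetry. Hence $u$ is a pure $N$-soliton.

{\bf 4. The solution is a hump.} Property (H1) follows from Step 3. For $x-2|t|$ large, the difference between $u$ and $b(t,x+y_*)$ is $O(e^{-(x-2|t|)/4})$, together with $k$ derivatives. After rescaling, this gives (H2) for small $c$.

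In view of (H2), property (H3) follows once we show that $u_{yy}(0,0)<0$ and that $u_y(0,y)<0$ for $y>0$. Constants are again independent of $c$. By \eqref{est}, $u(0,\cdot)$ is even and converges to $Q$ in $C^2$. This settles any fixed interval $[0,y_0]$. For $y\ge y_0$, with $y_0$ large, (H3) for $\bb_c$ gives $Z_1(0,y)\le-C^{-1}\ve^me^{-\sqrt cy}$. Therefore
\[
u_y(0,y)\le-C^{-1}\big(e^{-y}+\ve^me^{-\sqrt cy}\big)+C\ve e^{-9y/10}+C\ve^{7/4}e^{-ay}.
\]
For every $\theta\in[0,1]$, the parenthesis is at least $\ve^{m(1-\theta)}e^{-(\theta+\sqrt c)y}$. With $\theta=\frac45$ it dominates the second term. With $\theta=a-\frac1{20}$ it dominates the third, because then $m(1-\theta)\le\frac85$.
\end{proof}

We need one remark on admissibility. Let $f\to f_0$ in $C^1$, with $f(0)=f'(0)=0$. The operator $\cL$ is invertible on even functions. By the implicit function theorem, the soliton of speed $1$ for $f$ converges to $Q$ in $H^1$, and $\frac d{dc}\int Q_c^2$ at $c=1$ converges to $2(\Lambda,Q)>0$. The first condition in \eqref{adm} persists away from $s=0$. So admissibility only has to be checked near $s=0$.

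\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $k\ge6$ and $c_1=1$. Take $c=c_2$, $\gamma=0$ and $b=Q_c(x-ct)$. Then $\bb_c=\mathbf q(x-t)$, where $\mathbf q$ is the soliton of speed $1$ for $\mathbf f(s)=\ve^{-m}f_0(\ve s)$. These nonlinearities converge to $s^m$ in $C^\infty_{\rm loc}$, so (H1) and (H3) hold uniformly. For $x>0$,
\[
\mathbf q'=-\mathbf q\Big(1-2\mathbf q^{-2}\int_0^{\mathbf q}\mathbf f\Big)^{1/2}.
\]
Integrating, we find that for small $\mathbf q$, $e^{-x}$ equals $\mathbf q$ times a smooth positive function of $\mathbf q$. This gives (H2) with $\mathbf r=0$. Proposition \ref{main} now applies. Both speeds are admissible, by the remark above and because $f=f_0$ on $[0,A/2]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
We first prove the following statement by induction on $N\ge1$.

\emph{For every $J$ there is $\gamma\in C_c^J((0,\infty))$ such that $f=s^m+\gamma$ satisfies $sf>2\int_0^sf$ on $(0,\infty)$, and has bounded pure $j$-solitons with admissible speeds for all $j\le N$, the last one being a hump of order $J$.}

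For $N=1$ take $\gamma=0$. Assume the statement for $N-1$, with order $8J+10$, where $J\ge6$. Apply Proposition \ref{main} with $f_0=s^m$, with $k=J$, and with $\bb_c$ equal to the given hump. For small $c$, the rescaled multi-solitons already constructed take their values outside the support of $g$, so they remain solutions. The inequality $sf>2\int_0^sf$ holds on $(0,A/2]$ by scaling, and beyond because $f-s^m$ is small and compactly supported. Rescaling back proves the statement for $N$.

Now let $f_0$ be general, with $c_1=1$. Replace $f_0$ by $s^m+(f_0-s^m)\phi(s/s_0)$, where $\phi$ is smooth, $\phi=0$ on $[-1,1]$, and $\phi=1$ outside $[-2,2]$. As $s_0\to0$ this change tends to $0$ in $C^1$, and \eqref{hyp} holds uniformly. So the speed $1$ stays admissible. Fix a small $s_0$. For small $c$, the rescaled $(N-1)$-soliton of order $8k+10$ takes its values in $[-s_0,s_0]$, where $f_0=s^m$. Proposition \ref{main} applies once more and gives the theorem.
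\end{proof}

\appendix

\section{Proof of Lemma \ref{spaces}}\label{AppA}

(i) The weight $\varpi_\nu$ increases with $\nu$, and $\varpi_\nu\le4(\nu/\nu')^{4/3}\varpi_{\nu'}$. To see this, consider separately the cases where $\nu'^{1/3}\min(|y|,1)$ is smaller or larger than $1$. The first assertion follows.

Let $P=\br{\nu^{1/3}\min(|y|,1)}$, and define $P'$ in the same way from $y'$. On $\cC_\nu$ we have $P\le3\br{\nu t}^{1/3}$, so $\varpi_\nu\approx\br{\nu t}$. This gives the second assertion.

In \eqref{temp} only $\varpi_\nu$ needs attention. The general bound follows from $\br{\nu t'}\le\br T\br{\nu t}$ and $P\le\br YP'$. For the two special cases, let $M=\br{y-y'}\br{T/\br Y}$. Since $\br Y\le\br{y-y'}(P+P')$, we have $|T|\le M(P+P')$. If $\nu|t'|\le4MP'$, then $\varpi_\nu(t',y')\le25M^2$. Otherwise, $|t'|\le2|t|$ when $P\le P'$, and $\nu|t'|\le8M\br{\nu t}$ when $(t,y)\in\cC_\nu$. In each case $\varpi_\nu(t',y')\le CM^2\varpi_\nu(t,y)$.

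\smallskip
(ii) Write $\tilde\Omega_\nu=\br\nu^{-1/4}\Omega_\nu$. For $\nu'\ge\nu$, (i) gives $|\Delta_\nu v_{\nu'}|\le C(\nu/\nu')\tilde\Omega_\nu$. For $\nu'\le\nu$, letting $p(D)$ act on $v_{\nu'}$ gives
\[
|\Delta_\nu v_{\nu'}|\le C(\nu'/\nu)^{2n}\tilde\Omega_{\nu'}\le C(\nu'/\nu)\tilde\Omega_\nu .
\]
It remains to integrate in $\nu'$.

\smallskip
(iii) The first inequality follows from (i). For the second, only $\nu\ge1$ matters. We have $p(D)S_1=(1+2\pi_1)e^{-\pi_1}\Delta_1$, so \eqref{LP} gives $|p(D)v|\le C([v]+[p(D)v])e^{-a|y|}\Omega_1$. Now use $\Delta_\nu=\nu^{-2n}e^{-\pi_\nu}p(D)$ and (i).

\smallskip
For the remaining items, let $\|v\|_\cM\le1$. By \eqref{LP}, $v=v_0+\int_\la^\infty v_\nu\,d\nu/\nu$, where $v_0=S_\la v$ and the $v_\nu$ satisfy the bounds in (ii) up to a constant. We claim that
\begin{equation}\label{slow}
|D_j^\pm v_0|\le CE^{\min(j,\sigma)}\qquad(\pm t\ge0,\ j\le2n).
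\end{equation}
Let $x=\la(t-2|y|)$. Then $v_0=O(1)$ and $\prod_{j<n}(j^2-\partial_x^2)v_0=O(E^\sigma)$, together with all $x$-derivatives. We solve this differential equation on $x\ge0$. Since $\sigma\notin\mathbb Z$, we get $v_0=\sum_{j\le k}c_je^{-jx}+O(e^{-\sigma x})$, with bounded $c_j$ and with derivatives. As $D_j^+$ annihilates $e^{-ix}$ for $0\le i<j$, \eqref{slow} follows.

Conversely, \eqref{slow} implies $\|v_0\|_\cM\le C$. Indeed, $h^nE^\sigma\le C\tilde\Omega_\nu$, and
\begin{equation}\label{pD}
\nu^{-2n}p(D)=h^{2n}D_n^+D_n^-=h^{2n}\sum_{j=n}^{2n}C_jD_j^\pm .
\end{equation}

\smallskip
(iv) We have $|v-S_\nu v|\le C\tilde\Omega_\nu$. We claim that
\[
h^j|D_j^\pm S_\nu v|\le C\tilde\Omega_\nu^{\,\theta},\qquad \theta=\min(1,j/n),\quad 1\le j\le2n,\quad \pm t\ge0 .
\]
For $v_0$ this follows from $h^jE^{\min(j,\sigma)}\le(h^nE^\sigma)^\theta$. A piece $v_{\nu'}$ with $\nu'\le\nu$ contributes
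\[
C(\nu'/\nu)^j\tilde\Omega_{\nu'}^{\,\theta}\le C(\nu'/\nu)^{j-(2\sigma+1)\theta}\tilde\Omega_\nu^{\,\theta},
\]
and the exponent is positive. This proves the claim. The chain rule in the variable $e^{\mp\la t}$ now gives $h^j|D_j^\pm\Psi(t,y,S_\nu\mathbf v)|\le C\tilde\Omega_\nu$ for $n\le j\le2n$. By \eqref{pD}, $|\Delta_\nu\Psi(t,y,S_\nu\mathbf v)|\le C\tilde\Omega_\nu$. Replacing $S_\nu\mathbf v$ by $\mathbf v$ costs $O(\tilde\Omega_\nu)$.

\smallskip
(v) The primitives $\la\partial_t^{-1}\Delta_\nu^2\beta$ satisfy the bounds in (ii). The part $\beta_0$ vanishes at $\pm\infty$ and satisfies \eqref{slow} with $y=0$. So $\beta_0=O(e^{-\la|t|})$, and $\la\int_0^t\beta_0$ satisfies \eqref{slow}.

\smallskip
(vi) The bound in $C^\sigma(\R_t)$ is the usual one, since $\Omega_\nu\le h^\sigma$. For bounded $y$, $q\le3$ and $j\le k+1$,
\[
|\partial_q^jv_0|\le Cq^{\min(0,\sigma-j)},\qquad |\partial_q^jv_\nu|\le C(hq)^{\sigma-j}\br\nu^{-1/4}.
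\]
To estimate increments of $\partial_q^kv$, use $j=k+1$ for $\nu\le1/|t-t'|$ and $j=k$ for larger $\nu$. Since $\frac35+\frac14<1$, this gives \eqref{modulus} for $q,q'\le3$. By symmetry we obtain the bound in $C^\sigma([-1,1])$, which also covers $q'>3$.

\smallskip
(vii) Let $\|\mu\|_\cB\le1$, and decompose it as above. As in (vi), $\mu\in C^\sigma([-1,1])$. On $|z|\le\frac12$, the part $\mu_0$ is bounded in $C^{2n}$, and $|\partial_z^j\mu_\nu|\le Ch^{\sigma-j}(|z|+h)^\sigma$. Let $\Pi_\nu$ be the Taylor polynomial of $\mu_\nu$ of degree $2k+1$ at $0$. Its coefficients are $O(h^{1/5})$, hence integrable in $d\nu/\nu$.

Now rescale $z$ by $r$ and divide by $r^{2\sigma}$. For $h\ge r$, $\mu_\nu-\Pi_\nu$ is $O((r/h)^{4/5})$ in $C^{k+1}$. For $h\le r$, $\Pi_\nu$ is $O((h/r)^{1/5})$, and the $j$-th derivative of $\mu_\nu$ is $O((h/r)^{\sigma-j})$. Integrating in $\nu$ gives the decomposition.

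Conversely, a polynomial in $z$ satisfies \eqref{slow}. If $\mu^\flat$ is flat and $t\ge0$, then $\mu^\flat(q')$ differs from its Taylor polynomial of degree $k$ at $q$ by at most $C|q'-q|^\sigma(|z|+|q'-q|)^\sigma$. The operator $\Delta_\nu$ annihilates this polynomial, and
\begin{equation}\label{dq}
|q'-q|\le hq\,e^{2\nu|t-t'|},\qquad \Omega_\nu(t,0)\approx\big(hq(|z|+h)\big)^\sigma .
\end{equation}
So $|\Delta_\nu\mu^\flat|\le C\Omega_\nu(t,0)$.\qed

\section{Proof of Lemmas \ref{abel} and \ref{atoms}}\label{AppB}

\subsection{Proof of Lemma \ref{abel}}
By Lemma \ref{spaces}(vii), an even $\mu\in\cB$ is the sum of a polynomial of degree at most $k$ in $z^2$ and a flat function. We match the polynomial with $\sg_-$ and the remainder with $\sg_+$.

By Lemma \ref{spaces}(iv), $\cA\sg_-$ is bounded in $\cB$. If $U$ is replaced by $U_0$, then
\[
\cA\sg_-=\kappa^{-1/2}\int\sg_-(s)(\Theta(z)-s)^{-1/2}ds .
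\]
By the choice of $\mathcal P$, and since $\Theta''(0)\ge1/C$, the map from $\sg_-\in\mathcal P$ to the Taylor polynomial of degree $2k$ of this function has a bounded inverse. By \eqref{shape}, the same is true for $U$.

Let $\omega_1=\omega(1)$. Write $C_0^r$ for the functions of $C^r([0,\omega_1])$ that vanish at $0$ together with their derivatives of order less than $r$. The maps $z\mapsto r^{-2}\omega(rz)$ are uniformly $C^\sigma$ diffeomorphisms on $[\frac14,1]$. Hence, in the variable $\omega$, the even flat functions are exactly those of $C_0^\sigma$. By the Hardy--Littlewood theorem \cite[\S\S3, 13]{SKM}, the operator
\[
\cA_0\sg_+(\omega)=\int_\R\sg_+(\omega-\kappa\eta^2)\,d\eta=\kappa^{-1/2}\int_0^\omega\frac{\sg_+(s)}{\sqrt{\omega-s}}\,ds
\]
is an isomorphism from $C_0^{1/10}$ onto $C_0^{3/5}$. It commutes with differentiation, so it is also an isomorphism from $C_0^{\sigma-1/2}$ onto $C_0^\sigma$. It remains to show that $\cA-\cA_0=o(1)$ between these last two spaces.

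Regard $U$ as a function of $(\omega,\eta)$, and set $U_r=r^{-2}U(r^2\omega,r\eta)$ and $\sg_r=r^{1-2\sigma}\sg_+(r^2\,\cdot)$. Let $\|\sg_+\|\le1$. Then the $\sg_r$ are bounded in $C_0^{\sigma-1/2}$. By \eqref{shape} and $\nabla U(0,0)=0$, uniformly in $0<r\le1$,
\[
U_r=\omega-\kappa\eta^2+o(1)\quad\hbox{in }C^\sigma([\omega_1/4,\omega_1]\times[-L,L]),\qquad \max_\eta U_r=\omega .
\]
We must show that $\int\sg_r(U_r)d\eta-\cA_0\sg_r=o(1)$ in $C^\sigma([\omega_1/4,\omega_1])$. The uniform norm is clearly $o(1)$.

Differentiate $k$ times in $\omega$. Every term containing $\sg_r^{(j)}$ with $j<k$ has a factor $\partial_\omega^iU_r$ with $2\le i\le k$. Such a term is $o(1)$ in $C^{3/5}$. In the remaining term we use the Morse coordinate $\zeta$, defined by $U_r=\omega-\kappa\zeta^2$. This leaves
\[
\int\sg_r^{(k)}(\omega-\kappa\zeta^2)\,\phi(\omega,\zeta)\,d\zeta,\qquad \phi=o(1)\hbox{ in }C^2 .
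\]
Write $\phi=\phi(\omega,0)+\zeta\phi_1$. The first part gives $\phi(\omega,0)\cA_0\sg_r^{(k)}$, which is $o(1)$ in $C^{3/5}$. On functions of $\omega-\kappa\zeta^2$ we have $2\kappa\zeta\partial_\omega=-\partial_\zeta$. So, after an integration by parts, the second part is $o(1)$ in $C^1$.

Thus $\sg_-$ and the restriction of $\sg_+$ to $[0,\omega_1]$ are uniquely determined by $\mu$, with the required bound. Since $U\le\omega_1$, so is $G$. We extend $\sg_+$ beyond $\omega_1$ by its Taylor polynomial times a cutoff.\qed

\subsection{Proof of Lemma \ref{atoms}}
By Lemma \ref{spaces}(iv) and \eqref{cone}, the contribution of $\sg_-$ is of the type $G_*$. So let $\sg=\sg_+$. By symmetry we may fix $t\ge0$. Set
\[
\varrho=|z|+h,\qquad d=hq\varrho,\qquad \ell_\nu=\ell\sqrt d,\qquad \zeta=\eta-\eta_1(z).
\]
Then $hq\le\sqrt d\le\varrho$ and $\ell_\nu\le C\ell\sqrt h\le C\ell\br\nu^{-1/3}$. By \eqref{dq}, $\Omega_\nu(t,0)\approx d^\sigma$.

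We first prove the lemma with $d^\sigma$ in place of $\Omega_\nu$. That is, we write $\Delta_\nu\sg(U)$ as a term $O(\br\nu^{-1/4}d^\sigma)$ plus terms
\begin{equation}\label{goal}
(\sqrt d\,\partial_\eta)^j\,O\big(d^{\sigma-1/2}\br{\zeta/\sqrt d}^{-9/5}\big),\qquad j=0,1,2 .
\end{equation}

{\bf 1. Reduction to the $k$-th derivative.} Primes refer to the time of integration $t'$, and we put $\mathsf E=e^{\nu|t-t'|}$. For $j\le n$, the operator $\Delta_\nu$ contains the factor $h^jD_j^+$. Hence
\[
\Delta_\nu\psi(t)=\int_0^\infty\mathsf k_j(q')\,\partial_q^j\psi(q')\,dq',\qquad \mathsf k_{j+1}'=-\mathsf k_j,\qquad \int|\mathsf k_j|\,\mathsf E^Mdq'\le C_M(hq)^j .
\]
So powers of $\mathsf E$ are harmless. We have $|q'-q|\le hq\mathsf E^2$ and $|z'|\le C\varrho\mathsf E$. With $\zeta'=\eta-\eta_1(z')$, we have $|\zeta'-\zeta|\le\sqrt d\,\mathsf E^2$. On the support of $\sg(U)$, \eqref{cone} gives
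\[
|\eta|\le L|z'|/2,\qquad |\partial_q^iU|\le C|z'|^{2-i},\qquad |\sg^{(j)}(U)|\le C|z'|^{2(k-j)+1/5}\qquad(i,j\le k).
\]
We expand
\[
\partial_q^k\sg(U)=\sg^{(k)}(U)\,U_q^k+\sg'(U)\,\partial_q^kU+\mathcal E .
\]
By \eqref{modulus}, the increment of the second term between $q$ and $q'$ is $O(\varrho^\sigma(hq)^{3/5}\br\nu^{-1/4}\mathsf E^C)$. Since $\int\mathsf k_k=0$, this term contributes $O(\br\nu^{-1/4}d^\sigma)$.

The remainder satisfies $|\partial_q\mathcal E|\le C|z'|^{k-4/5}$ and is supported in $|\eta|\le L|z'|$. Using $\mathsf k_{k+1}$, we see that it contributes at most
\[
C(hq)^{k+1}\varrho^{k-4/5}\br{\zeta/\varrho}^{-2}\le Cd^{\sigma-1/2}\br{\zeta/\sqrt d}^{-9/5}.
\]

{\bf 2. The main term.} Fix a cutoff $\chi_0$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Let
\[
\phi=U_q^k\,\chi_0\big(\eta/(Lz')\big),\qquad \psi=\sg^{(k)}(U)-\sg^{(k)}(\omega(z)).
\]
The main term is $\psi\phi+\sg^{(k)}(\omega(z))\phi$. Since $|\sg^{(k)}(\omega(z))|\le C\varrho^{1/5}$, the second part is treated like $\mathcal E$. Moreover $|U-\omega(z)|\le C(\zeta'^2+d\,\mathsf E^3)$, so
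\[
|\psi|\le C\mathsf E^Cd^{1/10}\br{\zeta/\sqrt d}^{1/5}.
\]
The part $\psi\phi\chi_0(\zeta'/\sqrt d)$ therefore contributes $O((hq\varrho)^kd^{1/10}\br{\zeta/\sqrt d}^{-2})$. This is of the form \eqref{goal}.

For the other part we use that $\psi$ is constant along the level curves of $U$. Let $\phi_1=\phi\,(1-\chi_0(\zeta'/\sqrt d))$ and $\mathsf a=U_q/U_\eta$. In the sense of distributions,
\[
\partial_q(\psi\phi_1)=\partial_\eta(\psi\,\mathsf a\phi_1)+\psi\big(\partial_q\phi_1-\partial_\eta(\mathsf a\phi_1)\big).
\]
On the support of $\phi_1$ we have $\sqrt d/2\le|\zeta'|\le C|z'|$ and $|U_\eta|\approx|\zeta'|$. So for $i\le2$,
\[
|\nabla^i\mathsf a|\le C|z'||\zeta'|^{-1-i},\qquad |\nabla^i\phi_1|\le C|z'|^k|\zeta'|^{-i}.
\]
Applying the identity twice gives
\[
\partial_q^2(\psi\phi_1)=\sum_{j=0}^2\partial_\eta^j(\psi\tilde\phi_j),\qquad |\tilde\phi_j|\le C|z'|^{k+2}|\zeta'|^{j-4}.
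\]
We integrate against $\mathsf k_{k+2}$. The $j$-th term becomes
\[
\partial_\eta^j\,O\big(d^{k+2}(\sqrt d+|\zeta|)^{j-4+1/5}\big)=(\sqrt d\,\partial_\eta)^j\,O\big(d^{\sigma-1/2}\br{\zeta/\sqrt d}^{j-19/5}\big),
\]
which is again of the form \eqref{goal}.

{\bf 3. Localization to the core.} Multiply the decomposition by
\[
\chi_0\Big(\frac y{\min(|t|,1)^{1/3}+\nu^{-1/3}}\Big).
\]
Since $\ell_\nu\nu^{1/3}\le C$, this preserves its form. On the support of the cutoff, $d^\sigma\approx\Omega_\nu(t,y)$.

It remains to consider the points with $|y|\le L\ell$ where the cutoff is not $1$. There $|t|\le8|y|^3$ and $|y|\ge\nu^{-1/3}/2$. By \eqref{cone}, $G(t',y)\ne0$ forces $|y|\le L\ell\la|t'|$. Hence $\nu|t-t'|\ge\nu|y|/\la\ge h^{-2/3}/2$. At these points $E\approx1$, and
\[
|\Delta_\nu G|\le C\ell^{-1}\exp(-h^{-2/3})\le C\ell^{-1}h^{2\sigma+1}\le C\ell^{-1}\br\nu^{-1/4}\Omega_\nu .
\]
We put this last piece in $G_*$.\qed

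\end{document}
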